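\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\EF}{\mathsf{EF}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\PC}{\textnormal{\textsc{Pure-Circuit}}}
\newcommand{\NOR}{\mathsf{NOR}}
\newcommand{\PUR}{\mathsf{PURIFY}}

\title{\bfseries Improved Approximation and Hardness for Envy-Free\\ Cake Division with Connected Pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In connected cake division, the interval $[0,1]$ must be cut into $n$ intervals, one for each of $n$ agents with additive, normalized valuations. An envy-free division of this kind always exists, but finding one is intractable. We study how well envy-freeness can be approximated in polynomial time.

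The best previous algorithm, due to Barman and Kulkarni, finds a division that is $\left(\frac14+o(1)\right)$-additively and $\left(\frac12-o(1)\right)$-multiplicatively envy-free. We give an algorithm whose output is simultaneously $\frac15$-additively and $\frac12$-multiplicatively envy-free, with no lower-order terms. It is deterministic, makes $O(n^2)$ Robertson-Webb queries, and runs in $O(n^2\log n)$ time. It first computes a coarse partition of the cake and then refines it by a process of evictions and splits.

We also prove that the problem has no polynomial-time approximation scheme, additive or multiplicative, unless $\mathrm{PPAD}\subseteq\mathrm{FP}$. Specifically, it is PPAD-hard to find a division that is $10^{-7}$-additively envy-free, or one that is $\frac67$-multiplicatively envy-free.
\end{abstract}

\section{Introduction}
Cake cutting asks how to share a divisible resource among agents who disagree about the worth of its parts \cite{Ste48,RW98}. The cake is the interval $[0,1]$, and each of $n$ agents has an additive valuation $v_i$ with $v_i([0,1])=1$. When the resource is a strip of land or a period of time, a share is useful only if it comes in one piece. We therefore require a partition of the whole cake into intervals $I_1,\ldots,I_n$, where agent $i$ receives $I_i$. The division is envy-free if $v_i(I_i)\ge v_i(I_j)$ for all $i$ and $j$.

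Such a division exists in every instance \cite{Str80,Su99}, but the proofs are topological and do not give efficient algorithms. For three or more agents, no finite protocol finds one in the Robertson-Webb query model \cite{Str08}. Kawase, Roy, and Sanpui \cite{KRS26} recently showed that the problem is PPAD-complete for explicitly given additive valuations, even if additive envy $\Theta(n^{-4})$ is tolerated.

This leaves the question of constant approximations. A division is $\varepsilon$-$\EF$ if $v_i(I_i)\ge v_i(I_j)-\varepsilon$ for all $i,j$, and it is $\alpha$-mult-$\EF$ if $v_i(I_i)\ge\alpha\, v_i(I_j)$ for all $i,j$. Goldberg, Hollender, and Suksompong \cite{GHS20} achieved $\varepsilon=\frac13$ in polynomial time, and Arunachaleswaran et al.~\cite{ABKR19} achieved $\alpha=\frac12-o(1)$. Barman and Kulkarni \cite{BK23} then obtained $\varepsilon=\frac14+o(1)$ together with $\alpha=\frac12-o(1)$. To our knowledge these are still the best bounds for general $n$; see also the accounts in \cite{KRS26,MS26,FHLT26}. Barman and Kulkarni left open whether a polynomial-time approximation scheme (PTAS) exists.

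\paragraph{Our Results and Techniques.}
Our main result is an algorithm that computes a connected division that is both $\frac15$-$\EF$ and $\frac12$-mult-$\EF$ (Theorem~\ref{thm:main}). It lowers the additive constant and removes the loss from the multiplicative one. The algorithm has no accuracy parameter, and it makes $O(n^2)$ queries.

The algorithms of \cite{ABKR19,BK23} grow a partial allocation and, at the end, attach each unassigned interval to an assigned one. We work in the opposite direction. The whole cake is assigned throughout the main phase, and cuts are added but never moved. Each piece has an owner, who is entitled to a prefix of it. An agent without a piece goes to her favorite piece and asks for half of its value. Depending on where her half ends, she either evicts the owner or takes the part beyond the owner's prefix. Since pieces only shrink, an owner who is satisfied when she arrives stays satisfied until she is evicted. This gives the factor $\frac12$.

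The same rule gives additive envy $\frac15$, provided that no agent ever sees two pieces worth more than $\frac25$ each. If there is just one such piece, it is her favorite and she breaks it up herself. We establish this condition with an initial moving-knife sweep. The sweep is that of Goldberg et al.~\cite{GHS20}, run with threshold $\frac25$ in place of $\frac13$. The eviction step is in the spirit of the last-diminisher procedure \cite{Ste48} and of deferred acceptance \cite{GS62}.

Our second result rules out a PTAS unless $\mathrm{PPAD}\subseteq\mathrm{FP}$. For piecewise-constant densities, we show that finding a $\frac67$-mult-$\EF$ division is PPAD-hard (Theorem~\ref{thm:hard-mult}), and so is finding a $10^{-7}$-$\EF$ division (Theorem~\ref{thm:hard-add}). The closest earlier result is that of Kawase et al.~\cite{KRS26}. Their reduction needs inverse-polynomial precision, and they note that their hard instances admit an additive approximation scheme. We use a different construction, starting from the \PC{} problem of Deligkas et al.~\cite{DFHM24}. A Boolean value is encoded by the utility of a constant-size group of identical agents. The analysis compares the number of cuts that a gadget forces with the number available to it, a device familiar from reductions to consensus halving \cite{FFGZ18}.

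\paragraph{Additional Related Work.}
Br\^anzei and Nisan \cite{BN22} showed that $O(n/\varepsilon)$ queries determine a connected $\varepsilon$-$\EF$ division, though their search for it takes exponential time. For few agents, $\mathrm{poly}(\log\frac1\varepsilon)$ queries suffice. This was proved for four agents by Hollender and Rubinstein \cite{HR25}, and for five independently by Mackenzie and Suzuki \cite{MS26} and Filos-Ratsikas et al.~\cite{FHLT26}. From seven agents on, $(1/\varepsilon)^{\Omega(1)}$ queries are necessary \cite{MS26}. Arbitrarily small envy can be achieved efficiently under monotone likelihood ratios \cite{BR22}, and also when there are at most $\varepsilon n-1$ distinct valuations \cite{BK23}.

\medskip\noindent
\emph{Non-Contiguous Cake Division.} If shares may be disconnected, exact envy-freeness is attainable with a bounded number of queries \cite{AM16}. Recent protocols use polynomially many, in expectation \cite{MS26b} and deterministically \cite{Aziz26}.

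\section{Notation and Preliminaries}
Each agent $i\in[n]$ has a valuation $v_i$ on the cake $[0,1]$ that is nonnegative, additive, and normalized to $v_i([0,1])=1$. Valuations are also divisible, that is, $x\mapsto v_i([0,x])$ is continuous and vanishes at $0$. These are the assumptions of \cite{BK23}. Single points have no value, so we treat intervals that share only an endpoint as disjoint. Our algorithm accesses the valuations through the two Robertson-Webb queries \cite{RW98}, and we count each query and each arithmetic operation as one step.

\medskip\noindent
(i) $\Eval_i(x,y)$ returns $v_i([x,y])$.

\noindent
(ii) $\Cut_i(x,t)$, for $0<t\le v_i([x,1])$, returns the leftmost point $y$ with $v_i([x,y])=t$.

\paragraph{Allocations.}
An \emph{allocation} is a tuple $\mathcal I=(I_1,\ldots,I_n)$ of pairwise disjoint, possibly empty, intervals whose union is $[0,1]$. Agent $i$ receives the \emph{piece} $I_i$, and her \emph{utility} is $v_i(I_i)$. A \emph{cut} is a point at which two consecutive pieces meet.

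\paragraph{Approximate Envy-Freeness.}
We use the two standard relaxations.

\begin{definition}[$\varepsilon$-$\EF$ and $\alpha$-mult-$\EF$]
An allocation $\mathcal I$ is $\varepsilon$-$\EF$ if $v_i(I_i)\ge v_i(I_j)-\varepsilon$ for all $i,j\in[n]$. It is $\alpha$-mult-$\EF$ if $v_i(I_i)\ge\alpha\,v_i(I_j)$ for all $i,j\in[n]$.
\end{definition}

\section{A $\frac15$-$\EF$ and $\frac12$-mult-$\EF$ Algorithm}\label{sec:alg}
The algorithm maintains the following structure.

\begin{definition}[Marked Division]
A \emph{marked division} is a partition of $[0,1]$ into intervals, called pieces, in which every piece $[\ell,r]$ has an \emph{owner} and a \emph{mark} $c\in(\ell,r]$. Different pieces have different owners. The interval $[\ell,c]$ is the \emph{core} of the piece and $[c,r]$ is its \emph{tail}. An agent who owns no piece is \emph{free}.
\end{definition}

An owner may later lose her tail to another agent, so we measure her envy against her core alone.

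\begin{definition}[Secure Owners and Big Pieces]
An owner who values her core at $t$ is \emph{secure} if she values her tail, and every piece that she does not own, at no more than $\min\{2t,\,t+\frac15\}$. A piece $Q$ is \emph{big} for agent $i$ if $v_i(Q)>\frac25$.
\end{definition}

A marked division with no free agent is an allocation. Our goal is to reach one in which all owners are secure.

\subsection{Sweeping and Splitting}

\begin{algorithm}[h]
\caption{Sweep, Evict, and Split}\label{alg:main}
\textbf{Input:} Query access to the valuations $v_1,\ldots,v_n$.\\
\textbf{Output:} An allocation $(I_1,\ldots,I_n)$.
\begin{algorithmic}[1]
\STATE Set $x\gets0$ and let all agents be free.
\WHILE{some free agent $i$ has $v_i([x,1])\ge\frac25$}\label{line:loop1}
\STATE Among these agents, choose $i$ to minimize $y=\Cut_i(x,\frac25)$.
\STATE Create the piece $[x,y]$ with owner $i$ and mark $y$. Set $x\gets y$.
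\ENDWHILE
\STATE Extend the last piece to the point $1$, keeping its owner and its mark.\label{line:extend}
\WHILE{some agent is free}\label{line:loop2}
\STATE Let the \emph{mover} $i$ be the agent evicted in the previous iteration, if there is one, and any free agent otherwise.
\STATE Let $P=[\ell,r]$ be a piece maximizing $v_i(P)$. Let $j$ be its owner and $c$ its mark.
\STATE Set $t\gets\min\{\frac12v_i(P),\,\frac25\}$ and $y\gets\Cut_i(\ell,t)$.\label{line:target}
\IF{$y<c$}
\STATE \emph{Evict:} make $i$ the owner of $P$, move the mark to $y$, and make $j$ free.
\ELSE
\STATE \emph{Split:} replace $P$ by the piece $[\ell,c]$, with owner $j$ and mark $c$, and the piece $[c,r]$, with owner $i$ and mark $\Cut_i(c,t)$.
\ENDIF
\ENDWHILE\label{line:end2}
\RETURN the allocation in which every agent receives the piece she owns.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:main} has two phases. In Phase~I (Lines~\ref{line:loop1} to~\ref{line:extend}), a knife moves from left to right. The first free agent to see value $\frac25$ since the last cut takes that interval. Whatever is left at the end becomes the tail of the last piece. The loop runs at least once, so Phase~I ends with a marked division.

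In Phase~II (Lines~\ref{line:loop2} to~\ref{line:end2}), the mover asks for a core of value $t$ in her favorite piece. If a prefix shorter than the current core gives her that much, she replaces the owner. Otherwise she takes the tail. The cap $\frac25$ on $t$, and the rule that an evicted agent moves next, serve to handle an agent who values a single piece at more than $\frac45$.

Throughout the analysis, the symbols $i,j,P,\ell,r,c,t,y$ refer to the iteration of Phase~II under discussion.

\begin{claim}\label{claim:step}
Every iteration of Phase~II is well defined and produces a marked division. Afterwards, the mover owns a piece contained in $P$ and values its core at exactly $t$.
\end{claim}
\begin{proof}
The pieces cover the cake, so $v_i(P)>0$ and $0<t\le\frac12v_i(P)$. Hence $y$ exists and $\ell<y<r$. For an eviction, the claim is immediate. For a split we have $c\le y$, so $v_i([\ell,c])\le t$ and $v_i([c,r])\ge v_i(P)-t\ge t$. Thus $c<r$, and the new mark $\Cut_i(c,t)$ exists and lies in $(c,r]$.
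\end{proof}

\subsection{Runtime Analysis}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:main} terminates after $O(n^2)$ queries and can be implemented in $O(n^2\log n)$ time.
\end{lemma}
\begin{proof}
Phase~I has at most $n$ iterations, each with $O(n)$ queries.

In Phase~II, a split increases the number of owners by one and an eviction leaves it unchanged. So there are at most $n-1$ splits, and at most $2n-1$ distinct intervals ever occur as pieces in this phase. Fix one such interval $P$. As long as $P$ is a piece, its mark moves only to the left. The point $y$ in Line~\ref{line:target} depends only on $i$ and $P$. Once agent $i$ has evicted someone from $P$, the mark is at or to the left of this point, so she never evicts anyone from $P$ again. Hence there are at most $n(2n-1)$ evictions, and Phase~II has $O(n^2)$ iterations.

Each iteration makes at most two cut queries. Every agent evaluates every piece once, when it appears, which takes $O(n^2)$ queries in total. Keeping each agent's values for the current pieces in a balanced search tree gives the time bound.
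\end{proof}

The algorithm is also polynomial in the Turing model when the valuations are given explicitly. The routine proof is in Appendix~\ref{app}.

\begin{claim}\label{claim:bits}
If the valuations are given by rational piecewise-constant densities, then all numbers computed by Algorithm~\ref{alg:main} are rationals of polynomial bit length.
\end{claim}

\subsection{Approximation Guarantee}
We begin with the division produced by the sweep.

\begin{lemma}\label{lem:phase1}
At the end of Phase~I, every owner is secure and every agent has at most one big piece. Moreover, an agent who values a piece at more than $\frac45$ owns that piece and values its core at $\frac25$.
\end{lemma}
\begin{proof}
Suppose that agent $k$ is free when an interval $[x,y]$ is selected in the first loop. Then either $v_k([x,1])<\frac25$ or $\Cut_k(x,\frac25)\ge y$. In both cases $v_k([x,y])\le\frac25$.

Consider an agent who is still free at the end of Phase~I. She values every core at most $\frac25$. Only the last piece can have a tail of positive length, and she values this tail below $\frac25$ because the loop has stopped. So only the last piece can be big for her, and it is worth less than $\frac45$.

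Now consider an owner. She values her core at $\frac25$, every piece to its left at most $\frac25$, and the entire cake to the right of her mark at most $\frac35$. Hence she is secure. If she owns the last piece, no other piece is big for her, and both remaining assertions hold. Otherwise her piece equals her core, and all her big pieces lie to its right. As that region is worth at most $\frac35$, it contains at most one big piece and no piece worth more than $\frac45$.
\end{proof}

The next lemma shows that no agent ever comes to have two big pieces.

\begin{lemma}\label{lem:onebig}
The following hold at the start of every iteration of Phase~II.
\begin{itemize}
\item[(A)] Every agent has at most one big piece.
\item[(B)] If agent $k$ values a piece $Q$ at more than $\frac45$, then either she owns $Q$ and values its core at exactly $\frac25$, or she is the mover and values the core of $Q$ at most $\frac25$.
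\end{itemize}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:phase1} gives both statements for the first iteration. We assume them at the start of an iteration and prove them for the next.

Suppose that $v_k(Q)>\frac45$ for a piece $Q\ne P$. Then $Q$ is the unique favorite of $k$, so $k$ is not the mover. By (B), she owns $Q$ and values its core at $\frac25$. The iteration does not alter $Q$, so this remains true. It therefore suffices to check (B) for $P$, or for the two parts into which $P$ is split. For these pieces, only agents $k$ with $v_k(P)>\frac45$ matter. By (B), such an agent is $i$ or $j$, and she satisfies
\begin{equation}\label{eq:core}
v_k([\ell,c])\le\tfrac25,\qquad\text{with equality if }k=j.
\end{equation}
Also, if $k=i$ then $t=\frac25$.

\emph{Case 1: eviction.} The partition is unchanged, so (A) persists. If $k=i$, she now owns $P$ and values its core at $t=\frac25$. If $k=j$, she is the next mover, and the new core is contained in the old one, so she values it at most $\frac25$. Thus (B) persists.

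\emph{Case 2: split.} An agent gains a big piece only if both parts of $P$ are big for her. She would then value $P$ above $\frac45$ and $[\ell,c]$ above $\frac25$, contradicting \eqref{eq:core}. So (A) persists. If $k=j$, then by \eqref{eq:core} the two parts are worth $\frac25$ and at most $\frac35$ to her. If $k=i$, the left part is worth at most $\frac25$ to her, and she owns the right part with a core of value $t=\frac25$. Thus (B) persists.
\end{proof}

\begin{lemma}\label{lem:secure}
Throughout Phase~II, every owner is secure.
\end{lemma}
\begin{proof}
This is true initially by Lemma~\ref{lem:phase1}. Consider an iteration, and first take an agent who is an owner both before and after it. Her core does not change. Her tail either does not change or shrinks to a point. Every piece that she does not own afterwards is contained either in her old tail or in an old piece that she did not own. So she remains secure.

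The only new owner is the mover $i$, who values her core at $t$ by Claim~\ref{claim:step}. Write $M=v_i(P)$ and $b=\min\{2t,\,t+\frac15\}$. Let $Q\ne P$ be a piece at the start of the iteration. Since $P$ is her favorite, $v_i(Q)\le M$. If $Q$ were big for her, then $P$ would be big too, contrary to Lemma~\ref{lem:onebig}(A). Hence
\[
v_i(Q)\le\min\{M,\tfrac25\}\le\min\{2t,\tfrac25\}\le b.
\]
The second inequality holds because $2t=\min\{M,\frac45\}$. For the third, note that $b=2t$ when $t\le\frac15$, and $b>\frac25$ when $t>\frac15$.

It remains to bound her tail and, in the case of a split, the piece $[\ell,c]$. Both lie in $P$ and are disjoint from her core, so each is worth at most $M-t$ to her. If $M\le\frac45$, then $M-t=t\le b$. If $M>\frac45$, then $t=\frac25$ and $M-t\le\frac35=b$. Thus she is secure.
\end{proof}

The main theorem follows.

\begin{theorem}\label{thm:main}
For every cake division instance with $n$ agents, Algorithm~\ref{alg:main} computes an allocation with connected pieces that is both $\frac15$-$\EF$ and $\frac12$-mult-$\EF$. It makes $O(n^2)$ Robertson-Webb queries and runs in $O(n^2\log n)$ time.
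\end{theorem}
\begin{proof}
By Lemma~\ref{lem:time}, the algorithm stops within the stated bounds. At that point no agent is free, so the marked division is an allocation $(I_1,\ldots,I_n)$. Fix an agent $i$ and let $t_i\le v_i(I_i)$ be her value for her core. She is secure by Lemmas~\ref{lem:phase1} and~\ref{lem:secure}. Hence, for every $j\ne i$,
\[
v_i(I_j)\le\min\left\{2t_i,\ t_i+\tfrac15\right\}\le\min\left\{2v_i(I_i),\ v_i(I_i)+\tfrac15\right\}.\qedhere
\]
\end{proof}

\begin{remark}
Both bounds are tight for Algorithm~\ref{alg:main}, already for identical uniform valuations. With two agents, the pieces have lengths $\frac25$ and $\frac35$. With five agents, the lengths are $\frac15,\frac15,\frac3{20},\frac3{20},\frac3{10}$ in some order.
\end{remark}

\section{Hardness of Constant Approximation}\label{sec:hard}
In this section, valuations are given explicitly by rational piecewise-constant densities. We reduce from the following problem, which Deligkas, Fearnley, Hollender, and Melissourgos \cite{DFHM24} proved to be PPAD-complete.

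\begin{definition}[\PC]
An instance consists of a set $V$ of nodes and a set of gates, each on three distinct nodes. Every node is an output of exactly one gate. A solution is a map $x:V\to\{0,1,\bot\}$ that satisfies all gates, as follows.
\begin{itemize}
\item A $\NOR$ gate has inputs $p,q$ and output $w$. If $x[p]=x[q]=0$, then $x[w]=1$. If $x[p]=1$ or $x[q]=1$, then $x[w]=0$.
\item A $\PUR$ gate has input $p$ and outputs $q,w$. At least one of $x[q],x[w]$ lies in $\{0,1\}$. If $x[p]\in\{0,1\}$, then $x[q]=x[w]=x[p]$.
\end{itemize}
\end{definition}

We assume the standard restriction below, whose short proof is in Appendix~\ref{app}.

\begin{claim}\label{claim:fanout}
\PC{} remains PPAD-hard when every node is an input of at most one gate.
\end{claim}

\subsection{Pools, Chains, and Blocks}
Each node will be represented by a group of identical agents who share a private stretch of cake, their reservoir. If nearly all of them stay in the reservoir, their utility is low. A gate can raise it by creating more attractive pieces elsewhere than the group can fill. Whether it does so depends on which of two interleaved patterns its cuts follow, and the input selects the pattern.

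Fix the constants
\[
K=400,\qquad m=2K+1,\qquad N=150000.
\]
The agents are divided into \emph{pools} of $N$ agents with identical valuations. There is one pool for each node, named after that node, and there are further \emph{auxiliary} pools. The cake is a row of intervals of equal length, called \emph{beads}. Each bead is valued by exactly one pool, with uniform density. We state values before normalization. The beads of a pool are grouped into \emph{items} of three kinds:
\begin{itemize}
\item a \emph{reservoir} is one bead of value $100N$, and every pool has exactly one;
\item a \emph{link} is a pair of beads, not necessarily adjacent, of value $85$ each;
\item a \emph{sensor} is one bead of value $120$ or $144$.
\end{itemize}
An auxiliary pool has a reservoir, one link, and nothing else. The \emph{span} of an item is the smallest interval containing its beads.

\paragraph{Chains.}
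A chain has parameters $(p,w,y,\sigma)$, where $p\ne w$ are nodes, $y\in\{120,144\}$, and $\sigma\in\{0,1\}$. It consists of links $L_j=(a_j,b_j)$, for $0\le j\le2m$, and two sensors $S,S'$. The beads appear in the order
\[
a_0,\ S,\ a_1,\ b_0,\ a_2,\ b_1,\ a_3,\ b_2,\ \ldots,\ a_{2m},\ b_{2m-1},\ S',\ b_{2m}.
\]
Thus $a_{j+1}$ lies between $a_j$ and $b_j$, while $L_j$ lies entirely to the left of $L_{j+2}$. The sensor $S$ lies inside the span of $L_0$ and to the left of $L_1$. Symmetrically, $S'$ lies inside the span of $L_{2m}$ and to the right of $L_{2m-1}$.

Both sensors belong to pool $p$ and have value $y$. The $K$ links $L_{4k+\sigma}$, for $1\le k\le K$, belong to pool $w$. Each remaining link belongs to a new auxiliary pool.

\paragraph{Blocks.}
A \emph{separator} is a link whose two beads are adjacent and which belongs to a new auxiliary pool. The block $B(p,w,y,\sigma)$ is a row of $K$ chains with parameters $(p,w,y,\sigma)$, alternating with $K+1$ separators. We call $w$ the \emph{output} of the block. Each gate contributes two blocks:
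\begin{align*}
\NOR\text{ with inputs }p,q\text{ and output }w:&\qquad B(p,w,120,1)\ \text{ and }\ B(q,w,120,1),\\
\PUR\text{ with input }p\text{ and outputs }q,w:&\qquad B(p,q,120,0)\ \text{ and }\ B(p,w,144,0).
\end{align*}
The cake consists of all the blocks, in any order, followed by all the reservoirs. The first reservoir is that of the pool to which the leftmost separator belongs. The instance has $O(|V|)$ agents and beads, and it can be built in polynomial time.

Every node is the output of at most two blocks. By Claim~\ref{claim:fanout}, it has sensors in at most two blocks, and so it has at most $4K$ sensors. Hence the total value of the cake to any pool is at most
\begin{equation}\label{eq:total}
100N+2K^2\cdot170+4K\cdot144<10^8.
\end{equation}

\begin{claim}\label{claim:sep}
Between any two items of the same pool lies the entire span of an item of an auxiliary pool.
\end{claim}
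\begin{proof}
Items in different chains have a separator between them. Two items of one pool in the same chain are either the two sensors, with $L_2$ between them, or links $L_j,L_{j'}$ of the output with $j'\ge j+4$, with $L_{j+2}$ between them. Both $L_2$ and $L_{j+2}$ are auxiliary. The first reservoir is auxiliary and lies between the blocks and all other reservoirs. Finally, the first chain lies between the first reservoir and the link of its own pool.
\end{proof}

\subsection{Correctness of the Reduction}
Fix a $\frac67$-mult-$\EF$ allocation; this property is unaffected by normalization. Every agent values some piece positively, so every agent has positive utility. The \emph{level} $u_X$ of a pool $X$ is the least utility of an agent in $X$. Then pool $X$ values every piece at most $\frac76u_X$. Call an item of $X$ \emph{oversized} if its value exceeds $\frac76u_X$. No piece contains an oversized item, so there is a cut in the interior of its span. We say that a piece \emph{overlaps} an item if it meets one of its beads in positive length.

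\begin{lemma}\label{lem:levels}
Every pool $X$ has $u_X>85$, and every item of an auxiliary pool is oversized.
\end{lemma}
\begin{proof}
Since all utilities are positive, every piece contained in the reservoir of $X$ belongs to an agent of $X$. At most two other pieces overlap this reservoir. Hence some piece has value at least $100N/(N+2)>99.9$ to $X$, and $u_X>\frac67\cdot99.9>85$.

If $X$ is auxiliary, its $N$ agents share a total value of $100N+170$. So $u_X<101$ and $\frac76u_X<118$, which is less than the value of either of its items.
\end{proof}

By Claim~\ref{claim:sep} and Lemma~\ref{lem:levels}, a piece overlaps at most one item of each pool. We \emph{charge} each piece to the unique item of its owner's pool that it overlaps. A piece owned by an agent of $X$ thus receives value at least $u_X>85$ from the item to which it is charged. This has three consequences.
\begin{itemize}
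\item[(C1)] At most one piece is charged to any link or sensor, since such an item is worth at most $170$.
\item[(C2)] A piece charged to a link overlaps both of its beads, so it contains every bead between them.
\item[(C3)] Two consecutive links $L_j,L_{j+1}$ of a chain are not both charged. Indeed, by (C2), a piece charged to $L_j$ contains $a_{j+1}$, and a piece charged to $L_{j+1}$ would have to overlap $a_{j+1}$.
\end{itemize}

We say that the block $B(p,w,y,\sigma)$ is in \emph{state} $0$ if $y<u_p$, and in \emph{state} $1$ if $y>\frac76u_p$. It may be in neither state. In state $0$ its sensors cannot be charged, and in state $1$ they are oversized. The next lemma shows that the state determines which links are charged.

\begin{lemma}\label{lem:parity}
Suppose that a block is in state $s\in\{0,1\}$ and that, in each of its chains, all links $L_j$ with $j\equiv s\pmod2$ are oversized. Then, in all but at most one of its chains, the charged links are exactly the $L_j$ with $j\equiv s\pmod 2$.
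\end{lemma}
\begin{proof}
Let $f=m+1+s$. Every chain contains $f$ oversized items with pairwise disjoint spans. For $s=0$, these are the $m+1$ even links. For $s=1$, they are the $m$ odd links and the two sensors. The separators are oversized as well. Hence the block contains at least $Kf+K+1$ cuts, and so it contains at least $Kf+K$ whole pieces. Each of these pieces is charged to an item of the block. By (C1), at most $K+1$ of them are charged to separators. Therefore the chains receive at least $Kf-1$ charges in total.

Now consider one chain. If $s=0$, its sensors are not charged. By (C1) and (C3), the links $L_0,\ldots,L_{2m}$ receive at most $m+1=f$ charges, with equality only if exactly the even links are charged.

If $s=1$, then $L_0$ and $L_{2m}$ are not charged, because by (C2) such a piece would contain an oversized sensor. The links $L_1,\ldots,L_{2m-1}$ receive at most $m$ charges, with equality only if exactly the odd links are charged. The sensors receive at most two charges, so the total is again at most $f$.

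In both cases, each of the $K$ chains receives at most $f$ charges, and together they receive at least $Kf-1$. So all but at most one receive exactly $f$, and the lemma follows.
\end{proof}

Call a node $w$ \emph{high} if $u_w>145$ and \emph{low} if $u_w\le102$.

\begin{lemma}\label{lem:gate}
Let $w$ be a node.
\begin{itemize}
\item[(i)] If some block $B(p,w,y,\sigma)$ with output $w$ is in state $\sigma$, then $w$ is high.
\item[(ii)] If every block $B(p,w,y,\sigma)$ with output $w$ is in state $1-\sigma$, then $w$ is low.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), suppose that $u_w\le145$. Then $\frac76u_w<170$, so the links of $w$ are oversized. The other links of the block are auxiliary, and hence oversized too. Lemma~\ref{lem:parity} applies with $s=\sigma$. In at least $K-1$ chains, all $K$ links of $w$ are charged, since their indices have parity $\sigma$. Thus the agents of pool $w$ own at least $(K-1)K=159600>N$ pieces, which is impossible.

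For (ii), consider a block with output $w$. Its links of parity $1-\sigma$ are all auxiliary, so Lemma~\ref{lem:parity} applies with $s=1-\sigma$. Links of $w$ are therefore charged in at most one chain of this block. Summing over the at most two blocks with output $w$, at most $2K$ pieces are charged to links of $w$. At most $4K$ pieces are charged to sensors of $w$. Hence at least $N-6K=147600$ pieces are charged to its reservoir, and $u_w\le100N/147600<102$.
\end{proof}

\begin{theorem}\label{thm:hard-mult}
For valuations given by rational piecewise-constant densities, computing a $\frac67$-mult-$\EF$ allocation with connected pieces is PPAD-hard.
\end{theorem}
\begin{proof}
Given such an allocation for the instance above, set $x[w]=0$ if $w$ is high, $x[w]=1$ if $w$ is low, and $x[w]=\bot$ otherwise. This takes polynomial time.

If $x[p]=0$, then $u_p>144$, so every block containing sensors of $p$ is in state $0$. If $x[p]=1$, then $\frac76u_p\le119$, so every such block is in state $1$. In short, whenever $x[p]\in\{0,1\}$, these blocks are in state $x[p]$.

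Consider a $\NOR$ gate with inputs $p,q$ and output $w$. Its blocks have $\sigma=1$. If $x[p]=1$ or $x[q]=1$, then Lemma~\ref{lem:gate}(i) gives $x[w]=0$. If $x[p]=x[q]=0$, then Lemma~\ref{lem:gate}(ii) gives $x[w]=1$.

Consider a $\PUR$ gate with input $p$ and outputs $q,w$. Each of $q$ and $w$ is the output of exactly one block, which has $\sigma=0$. By Lemma~\ref{lem:gate}, if this block is in state $s$, then its output gets the value $s$. Hence $x[q]=x[w]=x[p]$ whenever $x[p]\in\{0,1\}$. Moreover, one of the two blocks always has a state. If $u_p>120$, then $B(p,q,120,0)$ is in state $0$. If $u_p\le120$, then $\frac76u_p\le140$ and $B(p,w,144,0)$ is in state $1$. So at least one of $x[q],x[w]$ lies in $\{0,1\}$.

Thus $x$ solves the \PC{} instance.
\end{proof}

Since every pool has bounded total value, the same instances give additive hardness.

\begin{theorem}\label{thm:hard-add}
For normalized valuations given by rational piecewise-constant densities, computing a $10^{-7}$-$\EF$ allocation with connected pieces is PPAD-hard.
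\end{theorem}
\begin{proof}
Normalize the instance above and take a $10^{-7}$-$\EF$ allocation. By \eqref{eq:total}, all envy is at most $10$ in the unnormalized values. We show that the allocation is $\frac67$-mult-$\EF$, so that the proof of Theorem~\ref{thm:hard-mult} applies.

Let $z$ be the number of pools that contain an agent of zero utility. There are at most $zN$ such agents. Each of these $z$ pools values every piece at most $10$, so its reservoir contains at least $10N-2$ whole pieces of positive length. At least $9N-2$ of them belong to agents of other pools, and those agents have zero utility. Since the reservoirs are disjoint, $z(9N-2)\le zN$, and hence $z=0$.

All utilities are therefore positive. As in Lemma~\ref{lem:levels}, at most $N+2$ pieces overlap any reservoir. So each agent values her favorite piece at some $M\ge100N/(N+2)>70$, and her utility is at least $M-10\ge\frac67M$.
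\end{proof}

\section{Conclusion and Future Work}
A connected division that is both $\frac15$-$\EF$ and $\frac12$-mult-$\EF$ can be found with $O(n^2)$ queries. Unless $\mathrm{PPAD}\subseteq\mathrm{FP}$, neither guarantee can be brought arbitrarily close to exact envy-freeness in polynomial time.

The thresholds themselves remain open. Under the same assumption, the best achievable additive bound lies between $10^{-7}$ and $\frac15$, and the best multiplicative factor lies between $\frac12$ and $\frac67$. We have not optimized the constants in the reduction. A natural next question is whether any constant factor larger than $\frac12$ can be achieved in polynomial time.

\appendix
\section{Missing Proofs from Sections~\ref{sec:alg} and~\ref{sec:hard}}\label{app}

\begin{proof}[Proof of Claim~\ref{claim:bits}]
Each function $F_i(x)=v_i([0,x])$ is piecewise affine with rational coefficients, and so is its inverse on the segments where $F_i$ increases. Let $D$ be ten times the product of the denominators of all these coefficients. Then $D$ has polynomial bit length.

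An evaluation query returns $F_i(y)-F_i(x)$. A cut query applies one of the inverse affine maps to $F_i(x)+t$. Apart from queries, the algorithm forms new numbers only in Line~\ref{line:target}. So each such step multiplies a common denominator of all numbers computed so far by at most $D^2$. There are $O(n^2)$ such steps by Lemma~\ref{lem:time}, and all the numbers lie in $[0,1]$. Hence they have $O(n^2\log D)$ bits.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:fanout}]
Suppose that a node $p$ is an input of $d\ge2$ gates. Add a binary tree of $\PUR$ gates on new nodes, with root $p$ and $d$ leaves, and let each of the $d$ gates read its own leaf in place of $p$. After doing this for all such nodes, every node is an input of at most one gate.

In any solution of the new instance, if $x[p]\in\{0,1\}$, then all leaves below $p$ have the value $x[p]$. Every gate condition either is independent of the inputs or is triggered by input values in $\{0,1\}$. Hence the restriction of $x$ to the original nodes solves the original instance.
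\end{proof}

\end{document}
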